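\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref,algorithm,algpseudocode}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\BE}{\mathbb E}
\newcommand{\BP}{\mathbb P}
\newcommand{\BR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\negl}{\mathrm{negl}}
\newcommand{\pp}{\mathsf{pp}}

\title{Generic and Efficient Private Learning with Few Users}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study when user-level differential privacy with few users is attainable in polynomial time. Ghazi et al.~\cite{fewexamples} showed that, for every statistical task, $m$ samples per user reduce the number of users needed by a factor of roughly $\sqrt m$, but their transformation is inefficient. We obtain this saving in polynomial time from any item-level private algorithm whose likelihood ratios can be estimated. This includes adaptive compositions of Laplace, Gaussian and efficiently samplable exponential mechanisms. For $n$ users and constant failure probability, our mechanism runs the given algorithm $O(1)$ times and estimates $O(n)$ likelihood ratios in expectation. It is private on every dataset even if the given algorithm is not. Hence it also privatizes any black-box estimator, in any dimension, with noise proportional to the \emph{typical} effect of one user.

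The assumption on likelihoods cannot be dropped. Under a standard cryptographic assumption, we give a task on which no polynomial number of samples per user saves an efficient algorithm more than a polylogarithmic factor in users. The same ideas address a question of Blanc et al.~\cite{axioms}: the parameter $\delta$ can be amplified efficiently when likelihood ratios can be estimated, and cannot be in general.
\end{abstract}

\section{Introduction}

People rarely contribute a single record to a dataset. A phone supplies many sentences to a language model, and a patient supplies many measurements to a study. User-level differential privacy hides all the records of a person at once. When participants are scarce, the main question is how far additional samples from each of them can substitute for additional participants.

Esfandiari, Mirrokni and Narayanan~\cite{fewusers} answered this question for mean estimation. With $m$ samples per user, the part of the error due to privacy shrinks by a factor of $\sqrt m$. This remains true down to $O(\frac1\eps\log\frac1\delta)$ users in any dimension, and their estimator runs in almost linear time. Ghazi et al.~\cite{fewexamples} later showed that the $\sqrt m$ saving is a general law, which holds for any task with an item-level private algorithm.

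The general law did not come with a usable algorithm. Its proof examines every way of deleting about $\frac1\eps\log\frac1\delta$ users, and the authors ask whether inefficiency is inevitable. Efficient user-level algorithms have therefore been designed one problem at a time. The obstacle is a familiar one. On random data, an item-level private algorithm already depends little on any one user. Privacy, however, must hold on all data, and it is not clear how to certify quickly that the dataset at hand is far from every bad one.

We give a mechanism that does not need such a certificate. We also show that, with no assumption on the item-level algorithm, no efficient transformation exists.

\subsection{Problem Formulation and Results}

A dataset consists of $n$ users, each holding $m$ samples. Two datasets are \emph{neighboring} if they agree outside the data of one user. Item-level privacy is the case $m=1$.

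\begin{definition}[\cite{dmns,ourdata}]
An algorithm $M$ is $(\eps,\delta)$-differentially private if $\BP[M(X)\in S]\le e^\eps\,\BP[M(X')\in S]+\delta$ for all neighboring $X,X'$ and all events $S$.
\end{definition}

Accuracy is measured on i.i.d.\ samples, and $\alpha$ denotes a failure probability. We write $p(o\mid Y)$ for the density of the output of an algorithm $A$ on input $Y$. Densities are taken with respect to a fixed $\sigma$-finite measure on a standard Borel space, and are jointly measurable. The notation $\tilde O$ hides logarithmic factors in all parameters.

\begin{definition}\label{def:audit}
A \emph{$\xi$-auditor} for $A$ is a randomized procedure that takes an output $o$ and two inputs $Y,Y'$ and returns a bit. Whenever $p(o\mid Y)>0$, the mean of this bit must be within $\xi$ of
\[\min\{1,\ p(o\mid Y')/p(o\mid Y)\}.\]
We call $A$ \emph{auditable} if it runs in polynomial time and, for every $\xi>0$, has a $\xi$-auditor whose running time is polynomial in $1/\xi$ and the input length.
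\end{definition}

Algorithms assembled from the standard noise-adding and exponential mechanisms are auditable, whatever efficiently computable functions they apply these mechanisms to (Proposition~\ref{prop:auditable}).

Our main contribution is a general mechanism that turns typical stability into worst-case privacy (see Theorem~\ref{thm:main}). Let $A$ be any auditable algorithm on $B$ users. Our mechanism takes $n=\tilde O(B/\eps)$ users, is $(\eps,\delta)$-differentially private on every dataset, and runs in expected time polynomial in the input length, $\log\frac1\delta$ and $\frac1\alpha$. Suppose that redrawing one user rarely lowers the likelihood of the output of $A$ by more than a constant factor. Then the output of our mechanism is distributed almost exactly as that of $A$.

First, this gives a polynomial-time transformation from item-level to user-level privacy (see Corollary~\ref{cor:user}). Suppose that a task has auditable $(\eps_0,\delta_0)$ item-level private algorithms using $\tilde O(N_{\rm stat}+N_{\rm priv}/\eps_0)$ samples, which is the usual form of such bounds. Then it has a polynomial-time $(\eps,\delta)$ user-level private algorithm with
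\begin{equation}\label{eq:law}
n=\tilde O\left(\frac1\eps\left(1+\frac{N_{\rm stat}}{m}+\frac{N_{\rm priv}}{\sqrt m}\right)\right)
\end{equation}
users. The inefficient transformation of~\cite{fewexamples} needs $\tilde O(\frac1\eps+\frac{N_{\rm stat}}m+\frac{N_{\rm priv}}{\eps^2\sqrt m})$ users. The two bounds agree for constant $\eps$. For small $\eps$, ours is better in the last term and worse in the middle one.

Next, we obtain an efficient private version of any estimator $f$ with values in $\BR^d$, given only the ability to evaluate it (see Corollary~\ref{cor:blackbox}). If redrawing one of its $B$ users typically moves $f$ by at most $\Delta$, then we release $f$ with Gaussian noise of scale $\tilde O(\Delta)$, using $\tilde O(B/\eps)$ users and evaluations. No bound on the worst-case sensitivity of $f$ is needed. Taking $f$ to be the mean recovers the error of~\cite{fewusers} on uncorrupted i.i.d.\ data, up to logarithmic factors, for $\tilde O(1/\eps)\le n\le d/\eps$.

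Finally, we show that auditability cannot simply be removed (see Theorem~\ref{thm:lb}). Under the decisional linear assumption, there is a task with efficient item-level private algorithms using $\lceil\lambda/\eps_0\rceil$ samples, where $\lambda$ is the security parameter. Yet every efficient user-level private algorithm needs $\Omega(\lambda/(\eps\log^2\lambda))$ users, for every polynomial $m$. Without computational limits, $\tilde O(1/\eps)$ users suffice once $m\ge\lambda^2$.

The same dichotomy holds for amplifying $\delta$. Blanc et al.~\cite{axioms} ask whether a $(O(1),O(N^{-3}))$-private algorithm on $N$ samples can be converted \emph{efficiently} into an $(\eps,\delta)$-private one on $\mathrm{poly}(N,\log\frac1\delta)/\eps$ samples. For auditable algorithms with $\eps_0=1$ we do this with $\tilde O(N/\eps)$ samples (Corollary~\ref{cor:delta}), and in general we show that it is impossible (Theorem~\ref{thm:lb}).

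Our results have some limits. We lose three logarithmic factors in the number of users, and the factor $1/\eps$ in \eqref{eq:law} also multiplies the non-private term. Unlike~\cite{fewusers}, we do not tolerate a constant fraction of corrupted users. An algorithm whose privacy relies on hidden subsampling need not be auditable. Our hard task is a cryptographic construction, and we do not know a natural task with the same gap.

\subsection{Related Work}

Efficient user-level private algorithms are known for discrete distributions~\cite{liu}, mean estimation~\cite{levy,fewusers,friendly,person} and convex optimization~\cite{asiliu,lowy}, among other problems. Generic transformations were first obtained through replicability and correlated sampling~\cite{gkm,stable}. These require each user to hold enough samples to solve the task alone, and in general they take time proportional to the size of the output space. The closest work to ours is that of Ghazi et al.~\cite{fewexamples}, who handle every $m$. We use one of their lemmas, which says that item-level privacy implies stability on random data. We replace their exhaustive search, which takes time $n^{\Omega(\log(1/\delta)/\eps)}$ even for auditable algorithms.

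Privatizing a black-box function goes back to sample-and-aggregate~\cite{nrs} and propose-test-release~\cite{ptr}. Sample-and-aggregate compares the values of $f$ on disjoint groups, which can be $\sqrt B$ times further apart than its values on groups that differ in one user. The wrappers of Kohli and Laskowski~\cite{kl} and of Linder et al.~\cite{linder} examine all small deletions from the dataset. Linder et al.\ prove query lower bounds for wrappers that are accurate on nearly the whole dataset. These do not apply to us, since we evaluate $f$ on a $1/\tilde O(1/\eps)$ fraction of the users. Steinke and Steinke~\cite{steinke} trade subsample size against evaluations for real-valued statistics.

Several ingredients of our mechanism have precedents. For outputs generated from a single record, Bindschaedler et al.~\cite{deniability} release an output only if many other records could have produced it. The mechanism of~\cite{fewusers} likewise favors points supported by many users, and we borrow its garbage outcome and random stopping (see also~\cite{liutalwar}). Running several reversible chains from one state to compare it with plausible alternatives is an idea of Besag and Clifford~\cite{besag} from hypothesis testing.

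On the negative side, Bun et al.~\cite{stable} used rerandomizable encryption to separate efficient privacy from efficient replicability. This rules out one route to user-level privacy, but does not bound the number of users. Our construction builds on their use of encrypted samples. It restricts the allowed homomorphic operations by attaching proofs, as in targeted malleability~\cite{bsw}.

\section{Our Techniques}

\paragraph{Checking an output instead of a dataset:} Arrange the users into $B$ \emph{seats}, with $L=\tilde O(1/\eps)$ candidates per seat. Select one candidate for each seat at random, and run $A$ on them to get $o$. We would like to release $o$ only if it could equally well have come from other users. Counting the selections that explain $o$ is out of reach, since there are $L^B$ of them. Sampling fresh selections does not help either, because the true selection is usually far more likely to produce $o$ than an independent one is.

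Instead, we start from the true selection and run the Metropolis chain~\cite{metropolis} for the posterior distribution of the selection given $o$. A step proposes a new candidate for one seat, and needs one likelihood ratio. We say that a chain \emph{survives} if every seat changes its occupant in every round. A user on whom $o$ depends strongly cannot be unseated, so the chain does not survive. On typical data, most proposals are accepted and it does.

\paragraph{Making the check private:} The check itself depends on the data. We also cannot assume that the chain mixes, since the posterior is arbitrary. Our proof uses only reversibility.

We run $k\approx\log\frac1\delta$ independent chains and release $o$ if all of them survive. This happens with probability $V^k$, where $V$ is the survival probability of one chain. Consider a user who is not in the true selection. A chain rarely proposes this user, who therefore changes $V$ by a small additive amount. So either $V^k$ changes by a factor close to $1$, or $V^k$ is exponentially small.

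Now consider a user who is in the true selection. A surviving chain drops this user in its first round. By convexity of $x\mapsto x^k$, we can compare our run with a run that has the same output $o$ but starts from the selection reached after that round. By reversibility, the total weight charged to any such selection is a small fraction of its own weight. The new run has one round fewer. To pay for this, we make the number of rounds random, with each value only twice as likely as the one below it.

\paragraph{Lower Bound Techniques:} In our hard task, samples are signed encryptions of bits. An answer is an encrypted noisy sum of signed samples, together with a proof that the noise is small. The proof statistically hides which samples were used, so the task is easy with item-level privacy. However, in an indistinguishable experiment the samples and the noise can be extracted from the proof. An efficient algorithm must therefore choose them essentially independently of the plaintexts. It is then a linear estimator, some user carries a $1/n$ share of its weight, and that user can shift the answer undetected by encrypting ones in place of zeros.

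\section{General Private Algorithm}\label{sec:alg}

In this section the data of a user is an arbitrary object, and $A$ is an algorithm on $B$ users. Fix $\eps,\delta,\alpha\in(0,\frac12]$ and set
\begin{equation}\label{eq:params}
k=\left\lceil\log_2\frac4{\eps\delta\alpha}\right\rceil,\qquad
u=\left\lceil8\ln\frac{2k^2B}\alpha\right\rceil,\qquad
L=\left\lceil\frac{20k^2u}\eps\right\rceil,\qquad n=BL.
\end{equation}
We index the users by pairs $(b,\ell)\in[B]\times[L]$. A \emph{selection} is a vector $\sigma\in[L]^B$, and $X_\sigma=(X_{1,\sigma_1},\dots,X_{B,\sigma_B})$ is the corresponding input to $A$.

\subsection{The Algorithm}

Fix an output $o$. A \emph{step at seat $b$} from the selection $\sigma$ draws a uniform proposal $\ell\in[L]$. If $\ell=\sigma_b$, nothing happens. Otherwise, let $\sigma'$ be $\sigma$ with its $b$th entry replaced by $\ell$, and call the auditor on $(o,X_\sigma,X_{\sigma'})$. If it returns $1$, the selection becomes $\sigma'$, and we say that seat $b$ \emph{moves}.

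A \emph{round} consists of $u$ steps at seat $1$, then $u$ steps at seat $2$, and so on up to seat $B$. A round is \emph{good} if every seat moves at least once during it. The full procedure is Algorithm~\ref{alg:main}, and we call lines 3--8 an \emph{attempt}.

\begin{algorithm}[h]
\caption{\textsc{DP-Release}$(X,A,\alpha,\eps,\delta)$}\label{alg:main}
\begin{algorithmic}[1]
\Loop
\State With probability $\alpha$, \textbf{return} $\bot$.
\State Draw $\sigma\in[L]^B$ uniformly, and run $A(X_\sigma)$ to get $o$.
\State Draw $R\in\{0,\dots,k\}$ with probability $q_R=2^R/(2^{k+1}-1)$.
\For{$j=1$ to $k$}
\State Start from $\sigma$ and run $R$ consecutive rounds for $o$, with fresh randomness.
\EndFor
\State If all $kR$ rounds were good, \textbf{return} $o$.
\EndLoop
\end{algorithmic}
\end{algorithm}

\subsection{Guarantees}

\begin{definition}
Let $Q$ be a distribution over the data of one user. Draw $Y\sim Q^B$ and $o\sim A(Y)$, and let $Y^{(b)}$ be $Y$ with its $b$th user redrawn independently from $Q$. We say that $A$ is \emph{$\gamma$-stable on $Q$} if, for every $b\in[B]$,
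\[\BP\big[p(o\mid Y^{(b)})<\tfrac14\,p(o\mid Y)\big]\le\gamma.\]
\end{definition}

\begin{theorem}\label{thm:main}
Let $A$ be any algorithm on $B$ users, let $n$ be as in \eqref{eq:params}, and run Algorithm~\ref{alg:main} with an $(\alpha/n)$-auditor for $A$. Then the following hold.
\begin{enumerate}
\item The algorithm is $(\eps,\delta)$ user-level differentially private over arbitrary datasets.
\item If the users are drawn i.i.d.\ from $Q$ and $A$ is $(\alpha/n)$-stable on $Q$, then the law of the output is within total variation distance $2\alpha$ of the law of $A(Y)$ for $Y\sim Q^B$.
\item On every dataset, the expected numbers of calls to $A$ and to the auditor are at most $1/\alpha$ and $n/\alpha$, respectively.
\end{enumerate}
\end{theorem}

For constant $\alpha$ and $\delta\le\eps$, the number of users is $O\big(\frac B\eps\log^2\frac1\delta\cdot\log(B\log\frac2\delta)\big)$. The main step in the proof is the following lemma, which compares single attempts on neighboring datasets.

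\begin{lemma}\label{lem:attempt}
Let $W_X(S)$ be the probability that one attempt on $X$ returns an output in $S$. For all neighboring $X,X'$ and all $S$,
\[W_X(S)\le e^{\eps/2}\,W_{X'}(S)+2^{1-k}.\]
\end{lemma}

\begin{remark}
It is enough to sample $A$ within total variation distance $2^{-k}$. This changes each $W_X(S)$ by at most $2^{-k}$, so the additive term in Lemma~\ref{lem:attempt} stays below $2^{3-k}$. Increasing $k$ by $2$ restores the privacy guarantee.
\end{remark}

We prove Lemma~\ref{lem:attempt} and Theorem~\ref{thm:main} in Appendix~\ref{app:main}.

\section{User-Level Private Algorithms}\label{sec:user}

We first describe a large class of algorithms to which Theorem~\ref{thm:main} applies efficiently. As in~\cite{fewusers}, running times count arithmetic operations on real numbers.

\begin{proposition}\label{prop:auditable}
Suppose that $A$ outputs the answers to polynomially many adaptively chosen queries, each of one of the following types.
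\begin{enumerate}
\item A polynomial-time function of the data, plus Laplace or Gaussian noise.
\item An exponential mechanism~\cite{mt} that can be sampled in polynomial time, with density proportional to $\exp(h(Y,o))$. Here $h$ is computable in polynomial time and changes by at most $1$ when one sample changes.
\end{enumerate}
Then $A$ is auditable.
\end{proposition}

Any post-processing of the answers can be applied after Algorithm~\ref{alg:main}, so it does not need to be auditable. We now state the transformation from item-level to user-level privacy.

\begin{corollary}\label{cor:user}
There is an absolute constant $c>0$ for which the following holds. Let $B=\lceil N/m\rceil$, and let $n$ be as in \eqref{eq:params}. Suppose that $A$ is an auditable algorithm on $N$ samples that is $(\eps_0,\delta_0)$ item-level private for
\[\delta_0=\frac{c\alpha}{nm},\qquad \eps_0=\frac c{\sqrt{m\ln(1/\delta_0)}}.\]
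Then there is an $(\eps,\delta)$ user-level private algorithm $M$ on $n$ users with $m$ samples each, running in expected time polynomial in the input length and $1/\alpha$. For every distribution $\mathcal D$, the law of $M$ on i.i.d.\ samples from $\mathcal D$ is within total variation distance $2\alpha$ of the law of $A$ on $N$ such samples.
\end{corollary}

In particular, $M$ solves every task that $A$ solves, with failure probability larger by at most $2\alpha$. Substituting $N=\tilde O(N_{\rm stat}+N_{\rm priv}/\eps_0)$ gives \eqref{eq:law}.

The required $\delta_0$ depends only polylogarithmically on the target $\delta$. With one sample per user, we therefore obtain efficient amplification.

\begin{corollary}\label{cor:delta}
Let $B=N$, and let $n=\tilde O(N/\eps)$ be as in \eqref{eq:params}. If $A$ is an auditable $(1,\frac\alpha{4n})$-private algorithm on $N$ samples, then the conclusion of Corollary~\ref{cor:user} holds with $m=1$.
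\end{corollary}

The next corollary does not start from a private algorithm at all.

\begin{corollary}\label{cor:blackbox}
Let $f$ be any measurable function of $B$ users with values in $\BR^d$, let $\Delta>0$, and let $n$ be as in \eqref{eq:params}. There is an $(\eps,\delta)$ user-level private algorithm on $n$ users that evaluates $f$ an expected $O(n/\alpha)$ times and has the following guarantee. Suppose that the users are i.i.d.\ from $Q$, and that for $Y\sim Q^B$ and every $b$,
\[\BP\big[\|f(Y)-f(Y^{(b)})\|_2>\Delta\big]\le\frac\alpha{2n}.\]
Then the law of the output is within total variation distance $2\alpha$ of that of $f(Y)+\mathcal N(0,s^2I_d)$, where $s=2\Delta\sqrt{\ln(2n/\alpha)}$.
\end{corollary}

For example, let the samples be i.i.d.\ from a distribution supported in an unknown ball of radius $r$, and let $f$ be the mean of all $Bm$ samples. By McDiarmid's inequality, we may take $\Delta=O(r\sqrt{\log(n/\alpha)}/(B\sqrt m))$. Since $n=\tilde O(B/\eps)$, the error is
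\[r\cdot\tilde O\left(\frac{\sqrt d}{\eps n\sqrt m}+\frac1{\sqrt{\eps nm}}\right)\]
with probability $1-O(\alpha)$. For $n\le d/\eps$ the first term dominates, and it matches the bound of~\cite{fewusers} up to logarithmic factors.

The proofs for this section are in Appendix~\ref{app:user}.

\section{Lower Bound}\label{sec:lb}

If $\mathsf{NP}\subseteq\mathsf{BPP}$, then every polynomial-time algorithm is auditable by approximate counting~\cite{stockmeyer}. So a lower bound needs a complexity assumption. We use the decisional linear (DLIN) assumption in bilinear groups~\cite{bbs}, against circuits of polynomial size.

A task in this section is indexed by a public parameter $\pp$, which is generated efficiently from a security parameter $\lambda$ and given to the algorithm. It determines the sample domain and the valid answers. An algorithm \emph{solves} the task if, for every $\pp$ and every distribution on the domain, it returns a valid answer with probability at least $2/3$. Privacy is required for every $\pp$, over datasets from the domain. All numbers of users and samples are polynomially bounded in $\lambda$.

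\begin{theorem}\label{thm:lb}
Under the DLIN assumption, there are tasks $\mathcal T_1$ and $\mathcal T_2$ with the following properties.
\begin{enumerate}
\item For every $\eps_0\le1$, an efficient $(\eps_0,\lambda^{-\log_2\lambda})$ item-level private algorithm solves $\mathcal T_1$ with $\lceil\lambda/\eps_0\rceil$ samples. However, suppose that a polynomial-time $(\eps,\delta)$ user-level private algorithm solves $\mathcal T_1$ with $n$ users and any number $m$ of samples per user, where $\eps\le1$ and $\delta\le\frac1{20n}$. Then for all large $\lambda$,
\[n\ge\frac\lambda{8\eps\lceil\log_2^2\lambda\rceil}.\]
\item For every $N\ge2$, an efficient $(1,N^{-3})$-private algorithm solves $\mathcal T_2$ with $N$ samples. However, every polynomial-time $(1,\delta)$-private algorithm that solves $\mathcal T_2$ with $N$ samples has $\delta\ge1/(200N^5)$ for all large $\lambda$.
\end{enumerate}
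\end{theorem}

Part 1 shows that the transformation of~\cite{fewexamples} cannot be made efficient for all tasks, even with access to the code of the item-level algorithm. Part 2 shows that no efficient transformation can make $\delta$ negligible in general, which answers the question of~\cite{axioms}. We prove Theorem~\ref{thm:lb} in Appendix~\ref{app:lb}.

\appendix

\section{Known Results}\label{app:known}

The first result says that an item-level private algorithm is stable when $m$ of its samples are redrawn.

\begin{lemma}[{\cite[Section 3.1]{fewexamples}}]\label{lem:pg}
There are absolute constants $c_1,C_1>0$ for which the following holds. Let $A$ be an $(\eps_0,\delta_0)$ item-level private algorithm on $m$ samples, where $\delta_0\le c_1$ and $\eps_0\sqrt{m\ln(1/\delta_0)}\le c_1$. Then, for every distribution $\mathcal D$ and independent $x,x'\sim\mathcal D^m$,
\[\BE_{x,x'}\Big[\sup_S\big(\BP[A(x)\in S]-2\,\BP[A(x')\in S]\big)\Big]\le C_1m\delta_0.\]
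\end{lemma}

This is stated in~\cite{fewexamples} for finite output spaces. For a standard Borel space, apply it to a refining sequence of finite partitions that generates the $\sigma$-algebra, and use monotone convergence.

\begin{lemma}[Subsampling~\cite{bbg}]\label{lem:sub}
Running an $(\eps,\delta)$-private algorithm on $K$ samples chosen uniformly without replacement from $N$ is $\big(\ln(1+\frac KN(e^\eps-1)),\frac KN\delta\big)$-private.
\end{lemma}

Under DLIN, the following three primitives exist. Their security holds against circuits of polynomial size.

\paragraph{Additive encryption~\cite{bbs}.} A public key defines an efficient group homomorphism $(a,\rho)\mapsto\Enc(a;\rho)$. The plaintext $a$ lies in a cyclic group of superpolynomial order, and the randomness $\rho$ is uniform in a finite abelian group. A ciphertext determines $a$, and the secret key recovers $a$ efficiently if $|a|$ is polynomially bounded. Encryptions of $0$ and of $1$ are computationally indistinguishable. Linear encryption with the message in the exponent has these properties.

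\paragraph{Signatures~\cite{goldreich}.} There is a stateless, perfectly correct signature scheme with deterministic verification that is existentially unforgeable under chosen-message attacks.

\paragraph{Dual-mode proofs~\cite{gos}.} There is a perfectly complete non-interactive proof system for circuit satisfiability with two computationally indistinguishable distributions of reference strings. Under a \emph{hiding} string, the law of the proof of a statement does not depend on the witness used. A \emph{binding} string comes with a trapdoor that efficiently extracts a witness from every accepted proof.

\section{Missing Proofs: Algorithms}

\subsection{Omitted Proofs from Section~\ref{sec:alg}}\label{app:main}

Throughout, let $\eta=u/L\le\eps/(20k^2)$. This bounds the probability that a given user is proposed during a given round.

For a dataset $X$ and an output $o$, let
\[\pi(\sigma)=L^{-B}\,p(o\mid X_\sigma)\]
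be the joint density of $(\sigma,o)$ in line 3. An \emph{exact} step accepts $\sigma'$ with probability $\min\{1,\pi(\sigma')/\pi(\sigma)\}$, and accepts always if $\pi(\sigma)=0$. Let $P_b$ be the transition matrix of an exact step at seat $b$. If $\sigma\ne\sigma'$ differ only at seat $b$, then $\pi(\sigma)P_b(\sigma,\sigma')=\frac1L\min\{\pi(\sigma),\pi(\sigma')\}$. Hence
\begin{equation}\label{eq:balance}
\pi(\sigma)P_b(\sigma,\sigma')=\pi(\sigma')P_b(\sigma',\sigma)\qquad\text{for all }\sigma,\sigma'.
\end{equation}
An exact round has transition matrix $P=P_1^u\cdots P_B^u$.

Exact steps never go from $\pi>0$ to $\pi=0$. So, from any $\sigma$ with $\pi(\sigma)>0$, we can couple $t$ actual steps with $t$ exact steps so that they agree except with probability $t\alpha/n$. For one round, this probability is $uB\alpha/n\le\eta$.

\begin{proof}[Proof of Lemma~\ref{lem:attempt}]
Let $X$ and $X'$ differ in user $(b^*,\ell^*)$, and let $F=\{\sigma:\sigma_{b^*}\ne\ell^*\}$ be the set of selections that omit this user. Fix $o$. The quantities $\pi$ and $P$ refer to $X$.

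Let $V_R(\sigma)$ be the probability that $R$ actual rounds on $X$, started from $\sigma$, are all good. Then $W_X$ has density
\[w_X(o)=\sum_{R=0}^kq_R\sum_\sigma\pi(\sigma)V_R(\sigma)^k.\]
For $\sigma\in F$, let $U_R(\sigma)$ be the probability that these $R$ rounds are all good and never propose $\ell^*$ at seat $b^*$. Such runs do not read the data of user $(b^*,\ell^*)$. So, for $\sigma\in F$, both $\pi(\sigma)$ and $U_R(\sigma)$ are the same for $X$ and for $X'$. It follows that
\begin{equation}\label{eq:G}
G(o):=\sum_{R=0}^kq_R\sum_{\sigma\in F}\pi(\sigma)U_R(\sigma)^k\ \le\ w_{X'}(o).
\end{equation}
We will bound $w_X(o)$ in terms of $G(o)$. Let $\zeta=(k+1)\eta\le\frac14$. For all $x\ge0$,
\begin{equation}\label{eq:power}
(x+\zeta)^k\le e^{4k\zeta}x^k+2^{-k}.
\end{equation}
Indeed, if $x\ge\frac14$ then $x+\zeta\le(1+4\zeta)x$, and otherwise $x+\zeta\le\frac12$.

\emph{Selections that omit the user.} For $\sigma\in F$, a union bound over the rounds gives
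\begin{equation}\label{eq:VU}
V_R(\sigma)\le U_R(\sigma)+R\eta.
\end{equation}
Therefore, by \eqref{eq:power},
\begin{equation}\label{eq:out}
V_R(\sigma)^k\le e^{4k\zeta}\,U_R(\sigma)^k+2^{-k}.
\end{equation}

\emph{Selections that contain the user.} Let $\sigma\notin F$ with $\pi(\sigma)>0$, and let $R\ge1$. If the first round is good and ends outside $F$, then seat $b^*$ left $\ell^*$ and later returned to it. This requires a proposal of $\ell^*$, so it has probability at most $\eta$. Writing $\tilde P$ for the transition matrix of an actual round, we get
\[V_R(\sigma)\le\eta+\sum_{\sigma'\in F}\tilde P(\sigma,\sigma')V_{R-1}(\sigma')\le\zeta+\sum_{\sigma'\in F}P(\sigma,\sigma')U_{R-1}(\sigma').\]
The second inequality loses $(R-1)\eta$ through \eqref{eq:VU} and $\eta$ through replacing $\tilde P$ by $P$. Since $\sum_{\sigma'\in F}P(\sigma,\sigma')\le1$, Jensen's inequality and \eqref{eq:power} give
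\begin{equation}\label{eq:in}
V_R(\sigma)^k\le e^{4k\zeta}\sum_{\sigma'\in F}P(\sigma,\sigma')U_{R-1}(\sigma')^k+2^{-k}.
\end{equation}

\emph{Reversing the first round.} Let $P^*=P_B^u\cdots P_1^u$. Repeated use of \eqref{eq:balance} shows that $\pi(\sigma)P(\sigma,\sigma')=\pi(\sigma')P^*(\sigma',\sigma)$. Started in $F$, the chain $P^*$ can leave $F$ only if one of its $u$ steps at seat $b^*$ proposes $\ell^*$. So, for every $\sigma'\in F$,
\begin{equation}\label{eq:flow}
\sum_{\sigma\notin F}\pi(\sigma)P(\sigma,\sigma')=\pi(\sigma')\sum_{\sigma\notin F}P^*(\sigma',\sigma)\le\eta\,\pi(\sigma').
\end{equation}

\emph{Summing.} Let $\bar p(o)=\sum_\sigma\pi(\sigma)$, which is a probability density in $o$. The terms of $w_X(o)$ with $R=0$ and $\sigma\notin F$ contribute at most $q_0\,\bar p(o)\le2^{-k}\,\bar p(o)$. We bound the other terms by \eqref{eq:out} and \eqref{eq:in}, and then use \eqref{eq:flow} and $q_R=2q_{R-1}$:
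\begin{align*}
w_X(o)&\le e^{4k\zeta}\Big(G(o)+\eta\sum_{R=1}^kq_R\sum_{\sigma'\in F}\pi(\sigma')U_{R-1}(\sigma')^k\Big)+2^{1-k}\,\bar p(o)\\
&\le e^{4k\zeta}(1+2\eta)\,G(o)+2^{1-k}\,\bar p(o).
\end{align*}
Finally, $4k\zeta+2\eta=(4k^2+4k+2)\eta\le10k^2\eta\le\eps/2$. Applying \eqref{eq:G} and integrating over $o\in S$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We start with privacy. Let $Z_X$ be the total mass of $W_X$, and let $g=\alpha/(1-\alpha)$. Extend $W_X$ by giving $\bot$ mass $g$. Summing a geometric series shows that the algorithm outputs an element of $S$ with probability $W_X(S)/(g+Z_X)$. Lemma~\ref{lem:attempt} remains true for the extended measures.

Our choice of $k$ gives $2^{1-k}\le\eps\delta\alpha/2$, which is at most both $(e^{\eps/2}-1)g$ and $\delta g$. Applying Lemma~\ref{lem:attempt} with $X$ and $X'$ exchanged,
\[g+Z_{X'}\le g+e^{\eps/2}Z_X+2^{1-k}\le e^{\eps/2}(g+Z_X).\]
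Hence
\[\frac{W_X(S)}{g+Z_X}\le\frac{e^{\eps/2}\,W_{X'}(S)}{g+Z_X}+\frac{2^{1-k}}g\le e^\eps\,\frac{W_{X'}(S)}{g+Z_{X'}}+\delta.\]

Next, we prove accuracy. The first attempt takes place with probability $1-\alpha$, and its value $o$ has exactly the law of $A(Y)$ for $Y\sim Q^B$. So it suffices to show that this attempt returns $o$ with probability at least $1-\alpha$. We may assume $R=k$, as extra rounds only make failure more likely. There are then $k^2uB\le n/20$ steps. Replacing all of them by exact steps changes any probability by at most $\alpha/20$.

Call an exact step \emph{obstructed} if its proposed selection $\sigma'$ has $\pi(\sigma')<\frac14\pi(\sigma)$, where $\sigma$ is the current selection. By \eqref{eq:balance}, exact steps preserve $\pi$. So, before any fixed step, the triple $(X,\sigma,o)$ has the same law as in line 3: $\sigma$ is uniform and independent of $X$, and $o\sim A(X_\sigma)$. If the step is at seat $b$ and proposes $\ell\ne\sigma_b$, then $(X_\sigma,X_{\sigma'},o)$ is therefore distributed as $(Y,Y^{(b)},o)$. By stability, the step is obstructed with probability at most $\alpha/n$. Thus, some step is obstructed with probability at most $\alpha/20$.

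Conditioned on the past, the probability that a step is unobstructed and does not move is at most $\frac1L+(1-\frac1L)\frac34\le\frac78$. So a given seat makes $u$ such steps in a given round with probability at most $(7/8)^u\le\alpha/(2k^2B)$. There are $k^2B$ pairs of a seat and a round. Altogether, the attempt fails with probability at most $\frac\alpha{20}+\frac\alpha{20}+\frac\alpha2\le\alpha$.

Finally, the expected number of attempts is at most $1/\alpha$ on every dataset. Each attempt calls $A$ once and the auditor at most $k^2uB\le n$ times.
\end{proof}

\subsection{Omitted Proofs from Section~\ref{sec:user}}\label{app:user}

\begin{proof}[Proof of Proposition~\ref{prop:auditable}]
Suppose there are $T$ queries. The ratio $p(o\mid Y')/p(o\mid Y)$ is the product of the $T$ ratios of conditional densities given the earlier answers. It suffices to estimate each of these within a factor $1\pm\xi'$, with failure probability $\xi'=\xi/(8T)$. We then return a bit whose mean is the product of the estimates, truncated at $1$.

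For a query of the first type, the ratio has an explicit formula. For a query of the second type, it equals $\exp(h(Y',o)-h(Y,o))\,Z(Y)/Z(Y')$, where $Z$ is the normalizing constant. Pass from $Y=Y_0$ to $Y'=Y_t$ by changing one sample at a time. Then
\[\frac{Z(Y_{j+1})}{Z(Y_j)}=\BE\big[\exp\big(h(Y_{j+1},o')-h(Y_j,o')\big)\big],\]
where $o'$ is drawn from the mechanism on $Y_j$. The quantity inside the expectation lies in $[1/e,e]$. By Hoeffding's inequality, $O((t/\xi')^2\log(t/\xi'))$ draws for each $j$ estimate the product of these $t$ ratios to the required accuracy.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:user}]
View $A$ as an algorithm on $B$ users that reads the first $N$ of their $Bm$ samples. Fix a seat $b$, and condition on the samples in the other seats. As a function of the $m$ samples in seat $b$, the algorithm is $(\eps_0,\delta_0)$ item-level private, so Lemma~\ref{lem:pg} applies if $c$ is small enough.

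Given $Y$ and $Y^{(b)}$, let $S=\{o:p(o\mid Y^{(b)})<\frac14p(o\mid Y)\}$. Then
\[\BP[A(Y)\in S]-2\,\BP[A(Y^{(b)})\in S]\ge\tfrac12\,\BP[A(Y)\in S].\]
Taking expectations shows that $A$ is $2C_1m\delta_0$-stable on $\mathcal D^m$. This is at most $\alpha/n$ for small $c$, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:delta}]
For the same set $S$, privacy gives $\BP[A(Y)\in S]\le\frac e4\BP[A(Y)\in S]+\frac\alpha{4n}$. Since $1-\frac e4\ge\frac14$, the algorithm $A$ is $(\alpha/n)$-stable, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:blackbox}]
Let $A(Y)=f(Y)+\mathcal N(0,s^2I_d)$, which has an exact auditor that evaluates $f$ twice. Suppose that $D=\|f(Y)-f(Y^{(b)})\|_2\le\Delta$. For $o\sim A(Y)$, the quantity $\ln\big(p(o\mid Y)/p(o\mid Y^{(b)})\big)$ is Gaussian with mean $D^2/(2s^2)\le\frac18$ and variance $D^2/s^2$. Since $\ln4-\frac18>1$, it exceeds $\ln4$ with probability at most $\exp(-s^2/(2\Delta^2))\le\alpha/(2n)$. So $A$ is $(\alpha/n)$-stable on $Q$, and Theorem~\ref{thm:main} applies.
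\end{proof}

\section{Missing Proofs: Lower Bounds}\label{app:lb}

\subsection{The Task and Its Item-Level Algorithms}

Fix polynomially bounded positive integers $K$ and $E$. The task $\mathcal T(K,E)$ uses the primitives of Appendix~\ref{app:known}, with the ciphertext group written additively.

The parameter $\pp$ consists of a public encryption key, a signature verification key and a hiding reference string. A sample is a pair $(c,s)$, where $c$ is an encryption of $0$ or $1$ and $s$ is a valid signature on $c$. An answer $(c,\tau)$ is valid if $\tau$ is an accepted proof of the following statement:
\begin{quote}
There exist validly signed ciphertexts $c_1,\dots,c_K$, not necessarily distinct, an integer $z$ with $|z|\le E$, and $\rho$, such that $c=c_1+\cdots+c_K+\Enc(z;\rho)$.
\end{quote}
The witness consists of the ciphertexts, their signatures, $z$ and $\rho$.

\begin{lemma}\label{lem:upper}
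For all integers $\kappa\ge2$ and $N\ge K$, there is an efficient algorithm on $N$ samples that always returns a valid answer to $\mathcal T(K,E)$ and is $\big(\ln(1+K(\kappa-1)/N),\ \kappa^{-E}K/N\big)$ item-level private.
\end{lemma}

\begin{proof}
First let $N=K$. Draw $z\in\{-E,\dots,E\}$ with probability proportional to $\kappa^{-|z|}$, and draw $\rho$ uniformly. Form $c$ from the $K$ samples, and prove the statement honestly.

Let $y$ be the sum of $z$ and the $K$ plaintexts. Given $y$, the ciphertext $c$ is a uniformly random encryption of $y$. Given $c$, the law of the proof does not depend on the witness. So the output is a data-independent randomized function of $y$.

Changing one sample shifts $y$ by at most $1$. This changes each probability by a factor of at most $\kappa$, except at one endpoint of the support, whose mass is at most $\kappa^{-E}$. So the algorithm is $(\ln\kappa,\kappa^{-E})$-private. For $N>K$, apply Lemma~\ref{lem:sub}.
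\end{proof}

\subsection{Efficient Algorithms Are Linear}

We write $\negl$ for a quantity that is eventually smaller than every inverse polynomial in $\lambda$.

\begin{lemma}\label{lem:linear}
Suppose that a polynomial-time $(\eps,\delta)$ user-level private algorithm $M$ solves $\mathcal T(K,E)$ with $n$ users, where $\eps\le1$. Then there are an event $H$ and integer random variables $z,w_1,\dots,w_n$ with the following properties.
\begin{enumerate}
\item $\BP[H]\ge\frac23-\negl$. On $H$, we have $|z|\le E$, $w_i\ge0$ for all $i$, and $\sum_iw_i=K$.
\item There is $\delta'=\delta+\negl$ such that, for all $i\in[n]$ and all integers $t\in[-E,K+E]$,
\[\BP[H,\ z+w_i\ge t]\le e^\eps\,\BP[H,\ z\ge t]+\delta'.\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $i\in\{0,\dots,n\}$, experiment $i$ generates all the keys and a dataset of fresh signed encryptions, and runs $M$ to get $(c,\tau)$. Every plaintext is $0$, except that for $i\ge1$ all the plaintexts of user $i$ are $1$. We write $\BP_i$ for probabilities in experiment $i$. Let $D_t$ be the event that $\tau$ is accepted and $c$ encrypts an integer in $[t,K+E]$.

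Condition on the keys. The samples in experiment $0$ are then i.i.d.\ from a distribution on the domain, and the datasets in experiments $0$ and $i$ can be coupled to be neighbors. Therefore
\begin{equation}\label{eq:hiding}
\BP_0[\tau\text{ is accepted}]\ge\tfrac23,\qquad\BP_i[D_t]\le e^\eps\,\BP_0[D_t]+\delta.
\end{equation}
These events can be decided efficiently with the decryption key. So \eqref{eq:hiding} still holds, up to $\negl$, if we generate a binding reference string instead and keep the same bound on the running time of $M$. From now on, all experiments use a binding string.

When $\tau$ is accepted, we use the trapdoor to extract a witness with ciphertexts $c_1,\dots,c_K$ and noise $z$. Let $H$ be the event that $\tau$ is accepted and every $c_j$ appears in the dataset. An accepted proof outside $H$ yields a forged signature, so it has negligible probability in every experiment. On $H$, assign each index $j$ to the first user who holds $c_j$, and let $w_i$ count the indices assigned to user $i$. In experiment $0$, these variables satisfy the first property.

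On $H$, the plaintext of $c$ is $z$ in experiment $0$ and $z+w_i$ in experiment $i$. So \eqref{eq:hiding} gives
\[\BP_i[H,\ z+w_i\ge t]\le e^\eps\,\BP_0[H,\ z\ge t]+\delta+\negl.\]
The event on the left is decided by running $M$ and the extractor, without the decryption key. By the security of the encryption and a hybrid argument over the $m$ ciphertexts of user $i$, its probability changes by $\negl$ when we replace $\BP_i$ by $\BP_0$. This is the second property. The negligible terms are uniform in $i$ and $t$, because the worst pair can be built into the distinguishing circuit.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lb}}

\begin{proof}
For the first part, let $\mathcal T_1=\mathcal T(K,E)$ with $K=\lambda$ and $E=\lceil\log_2^2\lambda\rceil$. The item-level algorithm is given by Lemma~\ref{lem:upper} with $\kappa=2$ and $N=\lceil\lambda/\eps_0\rceil$.

For the lower bound, sum the inequality of Lemma~\ref{lem:linear} over $t=-E+1,\dots,K+E$. This gives
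\[\BE[\mathbf 1_H\,(z+w_i+E)]\le e^\eps\,\BE[\mathbf 1_H\,(z+E)]+(K+2E)\delta'.\]
We have $0\le z+E\le2E$ on $H$, $e^\eps-1\le2\eps$, and $E\le K$ for large $\lambda$. Hence $\BE[\mathbf 1_H\,w_i]\le4\eps E+3K\delta'$. Summing over the users,
\[K\left(\tfrac23-\negl\right)\le4\eps En+3Kn\delta'.\]
Since $n\delta'\le\frac1{20}+\negl$, we get $4\eps En\ge K/2$ for large $\lambda$, as claimed.

For the second part, let $\mathcal T_2=\mathcal T(1,2)$. Lemma~\ref{lem:upper} with $\kappa=N$ gives an $(\ln2,N^{-3})$-private algorithm on $N$ samples.

For the lower bound, apply Lemma~\ref{lem:linear} with $n=N$ and $m=\eps=1$, and let $a_t=\BP[H,\ z\ge t]$. On $H$, some $w_i$ equals $1$. So, for $t=-1,\dots,3$,
\[a_{t-1}\le\sum_{i=1}^N\BP[H,\ z+w_i\ge t]\le N(e\,a_t+\delta').\]
Starting from $a_3=0$ and applying this five times,
\[\tfrac23-\negl\le a_{-2}\le N\delta'\sum_{j=0}^4(eN)^j\le110\,N^5\delta'.\]
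Since $N$ is polynomially bounded, $\delta\ge1/(200N^5)$ for all large $\lambda$.
\end{proof}

\end{document}
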